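# The Dubrovin–Zhang hierarchies of Hurwitz spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simple and double Hurwitz spaces are Frobenius manifolds whose principal hierarchies are Whitham hierarchies. We identify their full dispersive (Dubrovin–Zhang) hierarchies. For spectral curves of any genus, the hierarchy is the unique local solution of an explicit deformation of Fay's identity, and it governs the modulation of finite-gap solutions to all orders. For rational curves we give a scalar Lax form of all descendant flows. As an application we prove, in all genera, the conjecture of Brini, Carlet, Romano and Rossi relating Gromov–Witten theory to the rational reductions of the 2D Toda hierarchy.

## 1. Introduction

Dubrovin [D] constructed Frobenius structures on Hurwitz spaces, and Romano [R] extended them to double Hurwitz spaces. Their principal hierarchies are dispersionless limits or Whitham averages of soliton equations. The cohomological field theory (CohFT) of such a manifold also has a dispersive hierarchy, the Dubrovin–Zhang (DZ) hierarchy [DZ, BPS]. Two problems ask what this hierarchy is.

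* **Gromov–Witten theory.** Brini [Br] conjectured that the resolved conifold with anti-diagonal action is governed by the Ablowitz–Ladik hierarchy. Continuing the programme announced in [R], Brini, Carlet, Romano and Rossi [BCRR] conjectured that local orbifold lines and their resolutions are governed by the rational reductions of 2D Toda (RR2T). They verified this in genus at most one.
* **Whitham theory.** For spectral curves of positive genus, Dubrovin's problem is to relate deformations of DZ type to the higher corrections of the Whitham equations; see [Mal].

**Previous results.** Lax forms are known for particular families of rational curves:

* Gelfand–Dickey [Ko, G2];
* extended bigraded Toda [MT, CL];
* constrained KP [CLPS, FYZ];
* fractional Volterra [LYZZ];
* $q$-deformed KdV and Ablowitz–Ladik, for Frobenius structures with non-flat unit [LQWZ, LWZ].

Xiong, Yu and Zhou [XYZ] recently expressed the all-genus potential of the anti-diagonal conifold through that of $\mathbb P^1$. This ties the first case of the conjecture of [BCRR] to the extended Toda hierarchy. For general Hurwitz spaces, dispersionless Lax forms are known [Kr, Ba, Ma].

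In positive genus, Borot and Eynard [BE] conjectured that a theta-function completion of topological recursion is KP integrable, and this was proved in [ABDKS]. Guo, Ji and Zhang [GJZ] proved a version for part of the descendant potential when the covering map has one pole. These theorems do not characterize the DZ hierarchy. As far as we know, it had not been identified for any Hurwitz space of positive genus.

**New results.**

* **Theorem A** characterizes the DZ hierarchy, for every genus and ramification type, as the unique local solution of an explicit equation. Its corollary gives Whitham modulation to all orders. The existence half is a form of the theorem of [ABDKS], which we reprove in the form we need. The characterization is new.
* **Theorem B** gives a Lax form for every rational spectral curve with simple critical points, with arbitrary poles and residues.
* **Theorem C** proves the conjecture of [BCRR] for all bidegrees. It also identifies the hierarchy of every smooth semi-projective toric Calabi–Yau threefold with generic Calabi–Yau weights.

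All statements concern formal series in the dispersion parameter $\hbar$. The main tool, Lemma 2, develops Givental's idea [G2] of reducing a vertex operator near a critical point to the KdV vertex operator.

## 2. Setting and statements

### 2.1 Hurwitz Frobenius manifolds

Let $\Sigma$ be a compact Riemann surface of genus $\mathfrak g$ with a symplectic homology basis $\mathfrak a_l,\mathfrak b_l$. Let $dx$ be a meromorphic differential with at least one pole. Assume that its zeros $P_1,\dots,P_N$ are simple and that $N\ge1$. Choose a branch of $x$ near each $P_i$ and put
$$u_i=x(P_i),\qquad \zeta_i=\sqrt{2(x-u_i)}.$$

Cut out a small disc around each $P_i$ and glue it back with the branch point $u_i$ displaced. This gives a family of curves over a small polydisc $M$, in which the complement of the discs does not vary. The derivatives $\partial_i=\partial/\partial u_i$ are taken at fixed $x$. The vector field $e=\sum\partial_i$ only adds a constant to $x$; we call this *translation invariance*.

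If $x=\lambda$ is a meromorphic function, $M$ is open in a Hurwitz space. If $x=\log\lambda$, it is open in a double Hurwitz space.

Let $B$ be the Bergman kernel with zero $\mathfrak a$-periods and $E$ the prime form [F]. Unless stated otherwise, forms are trivialized by $dx$. Let $\xi_j$ be a primitive of $B(\cdot,P_j)/d\zeta_j$, so that $\xi_j=-1/\zeta_j+O(1)$ at $P_j$. Rauch's formulas read
$$\partial_jB(P,Q)=d\xi_j(P)\,d\xi_j(Q),\qquad \partial_j\log E(P,Q)=-\tfrac12\big(\xi_j(P)-\xi_j(Q)\big)^2. \tag{1}$$

For a tuple $f=(f_i)$ with $f_i\in\mathcal O(M)[[\zeta_i]]$, let $f[i]$ be the coefficient of $\zeta_i$ in $f_i$. A *datum* is such a tuple, taken modulo even series, that satisfies
$$\partial_jf_i\equiv f[j]\,\xi_j\pmod{\text{even series in }\zeta_i}. \tag{2}$$
Primitives of the horizontal differentials of [R] are data. By (1), a point $Q$ defines a datum, the primitive of $B(\cdot,Q)/dx(Q)$. A 1-chain $C$ also defines one, the primitive of $\int_CB$. We denote these data by $Q$ and $C$.

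A datum is *primary* if $e(f[i])=0$ for all $i$. Fix a primary datum $p$ with all $p[i]\ne0$. The metric $\sum p[i]^2du_i^2$, with the $\partial_i$ as idempotents, makes $M$ a Frobenius manifold with flat unit $e$. Indeed, (1) and translation invariance give the Darboux–Egorov equations for $\beta_{ij}=B(P_i,P_j)/d\zeta_id\zeta_j$. For $x=\lambda$ this is Dubrovin's structure. For $x=\log\lambda$ it is Romano's dual-type structure of charge one.

Data define commuting flows, and pairings $\langle f,g\rangle$ up to additive constants, by
$$\partial_fu_i=\frac{f[i]}{p[i]}\,u_i',\qquad \partial_i\langle f,g\rangle=f[i]\,g[i].$$
Here a prime denotes $\partial_X=\partial_p$. The functions $\langle p,f\rangle$ with $f$ primary are the flat coordinates.

### 2.2 The DZ hierarchy

We use the CohFT whose $R$-matrix is the Laplace transform of $B$; see Section 3. For $x=\lambda$ it is the usual homogeneous CohFT. Its genus $h$ descendant potential $F_h$, for $h\ge1$, is a function of the jets of $u$. Put
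$$\langle\!\langle f,g\rangle\!\rangle=\langle f,g\rangle+\sum_{h\ge1}\hbar^{2h}\,\partial_f\partial_gF_h .$$
Define $U=u+O(\hbar^2)$ by requiring $\langle p,f\rangle(U)=\langle\!\langle p,f\rangle\!\rangle$ for all primary $f$.

The *DZ hierarchy* consists of the flows $\partial_f$ written in the variables $U$. The descendant flows $\partial/\partial t^{\alpha,k}$ come from particular data $f_{\alpha,k}$. A *tau function* of a solution is a $Z$ with $\hbar^2\partial_f\partial_g\log Z=\langle\!\langle f,g\rangle\!\rangle$. The total descendant potential is one.

**Definition.** A *local deformation* is a family
$$\langle\!\langle f,g\rangle\!\rangle=\langle f,g\rangle(U)+\sum_{k\ge1}\hbar^kc_k(f,g) \tag{3}$$
with two properties.

* Each $c_k$ is a symmetric bilinear form in finitely many odd Taylor coefficients of $f$ and $g$, and its coefficients are differential polynomials in $U$.
* $c_k(p,f)=0$ for primary $f$.

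Its flows are defined by $\partial_g\langle p,f\rangle(U)=\partial_X\langle\!\langle f,g\rangle\!\rangle$ for primary $f$. They are not assumed to commute.

### 2.3 Arbitrary genus

Let $C$ be a path from $Q$ to $P$. For $n\in(\frac12\mathbb Z)^{\mathfrak g}$, write $n$ also for the cycle $\sum n_l\mathfrak b_l$. We fix the additive constants as follows: $\langle P,Q\rangle=B(P,Q)$, pairings with $n$ are integrals of $B$, and $\langle C,C\rangle=-2\log E(P,Q)$. This is consistent with (1). Set
$$\mathcal S(y)=\frac{\sinh(y/2)}{y/2},\qquad \mathcal E(f)=\exp\big(\mathcal S(\hbar\partial_f)^2\langle\!\langle f,f\rangle\!\rangle\big),\qquad J_n(P)=\mathcal S(2\hbar\partial_n)\langle\!\langle n,P\rangle\!\rangle .$$

**Theorem A.** *The DZ hierarchy is the unique local deformation such that*
$$\sum_{n\in\mathcal N}\mathcal E(C+n)=\sum_{n\in\mathcal N}\mathcal E(n)\Big(\cosh(\hbar\partial_n)\langle\!\langle P,Q\rangle\!\rangle+2J_n(P)J_n(Q)\Big) \tag{4}$$
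*for all $P,Q,C$ and every coset $\mathcal N$ of $\mathbb Z^{\mathfrak g}$ in $(\frac12\mathbb Z)^{\mathfrak g}$.*

At each order in $\hbar$ the sums converge to derivatives of theta functions. At $\hbar=0$, equation (4) is Fay's identity.

**Corollary.** *For any DZ tau function $Z$, the modulated theta series $\mathcal T=\sum_{n\in\mathbb Z^{\mathfrak g}}e^{\hbar\partial_n}Z$ satisfies the Toda equation*
$$\hbar^2\,\mathcal T^2\,\partial_P\partial_Q\log\mathcal T=(e^{\hbar\partial_C}\mathcal T)(e^{-\hbar\partial_C}\mathcal T). \tag{5}$$
*If $x$ has degree two and a single pole, every solution of the DZ deformation of the $\mathfrak g$-phase Whitham equations gives a modulated $\mathfrak g$-gap solution of KdV to all orders in $\hbar$.*

The meaning of the series $\mathcal T$ is made precise in Section 5.3.

### 2.4 Rational curves

Let $\mathfrak g=0$. At each pole $o$ of $dx$ choose a local coordinate $w_o$ independent of $u$. Choose the global coordinate $z$ and the datum $p$ in one of two ways.

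* **(T)** $0$ and $\infty$ are poles of $dx$, $z=w_\infty^{-1}+O(1)$, and $p=\log z$.
* **(K)** $\infty$ is a multiple pole of $dx$, $z=w_\infty^{-1}+O(w_\infty)$, and $p=z$.

Every $dx$ admits at least one of these choices. Translation of $x$ rescales $z$ in case (T) and translates it in case (K), so $p$ is primary.

A *symbol* is a series in $\hbar$ whose coefficients are functions of $z$ and $X$. Symbols are multiplied by
$$\mathbf a\star\mathbf c=\sum_n\frac{\hbar^n}{n!}\,\partial_p^n\mathbf a\;\partial_X^n\mathbf c,$$
with derivatives of symbols taken at fixed $z$. Thus $z$ stands for $\Lambda=e^{\hbar\partial_X}$ in case (T) and for $\hbar\partial_X$ in case (K). For $\mathbf x=x+O(\hbar)$ and a holomorphic germ $\mu$, put $\mu(\mathbf x)=\operatorname{Res}_{t=x}\mu(t)(t-\mathbf x)^{-1}dt$, using the $\star$-inverse.

Call $\mathbf x=x(z;u(X))+\sum_{k\ge1}\hbar^k\mathbf x_k$ *admissible* if:

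1. each $\mathbf x_k$ is rational in $z$ and holomorphic away from the poles of $dx$;
2. at each pole $o$, the symbol $W_o=w_o(\mathbf x)$ is holomorphic, where $w_o$ is regarded locally as a function of $x$;
3. in case (T), $W_0=O(z)$ and $W_\infty=z^{-1}+O(z^{-2})$; in case (K), $W_\infty=z^{-1}+O(z^{-3})$.

A *weighted cycle* $\gamma$ is a finite oriented graph avoiding the poles and the discs. Each edge carries a holomorphic germ $\mu(x)$ independent of $u$, and the signed sum of the germs at each vertex is zero. Put
$$f_\gamma(z)=\frac1{2\pi i}\int_\gamma\frac{\mu(x(\tilde z))\,d\tilde z}{\tilde z-z},\qquad K_\gamma(z)=\frac1{2\pi i}\int_\gamma\frac{\mu(\mathbf x)(\tilde z)\,d\tilde z}{\tilde z-z}.$$
By (1), $f_\gamma$ is a datum. Denote its flow by $\partial_\gamma$.

**Theorem B.** *There is a symbol $\mathbf x[U]=x(z;U)+O(\hbar)$, whose coefficients are differential polynomials in $U$, with the following properties.*

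1. *The admissible symbols are exactly the $\mathbf x[U(X;\hbar)]$. The values of $\mathbf x[U]$ at any $N$ distinct points other than poles are related to $U$ by a Miura transformation.*
2. *For every weighted cycle $\gamma$, the DZ flow $\partial_\gamma$ is*
$$\hbar\,\partial_\gamma\mathbf x=[K_\gamma,\mathbf x]. \tag{6}$$
3. *Every descendant flow is of the form $\partial_\gamma$.*

### 2.5 Gromov–Witten theory

Let $a,b\ge0$ and $m\ne-a,-b$ be integers, with $a+b\ge1$. The $m$-generalized RR2T of bidegree $(a,b)$ [BCRR] is the reduction of 2D Toda given by
$$L_1^{a+m}=L_2^{-(b+m)}=L=\Lambda^m\mathbf A\mathbf B^{-1},$$
$$\mathbf A=\Lambda^a+\dots+\alpha_0,\qquad \mathbf B=1+\dots+\beta_b\Lambda^{-b}.$$
Here $L$ is expanded at $z=\infty$ for $L_1$ and at $z=0$ for $L_2$. Let $\lambda=z^m\mathbf A_0(z)/\mathbf B_0(z)$ be its principal symbol.

**Theorem C.**

1. *The DZ hierarchy of $x=\log\lambda$, $p=\log z$ is Miura equivalent to the RR2T together with its flows (6). The descendant flows are given by weights polynomial in $\log L$. DZ tau functions are 2D Toda tau functions.*
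2. *Let $\mathcal X$ be a semi-projective toric Calabi–Yau 3-orbifold with mirror curve $\mathbf A_0(z)-z_1\mathbf B_0(z)=0$. Let the Calabi–Yau torus act with the weights for which $x=\log z_1+m\log z$. After a constant rescaling of $\hbar$, the all-genus descendant potential of $\mathcal X$ is a tau function of this RR2T.*
3. *For any smooth semi-projective toric Calabi–Yau threefold with generic Calabi–Yau weights, the DZ hierarchy is the one that Theorem A attaches to the mirror curve.*

Potentials are expanded at a generic point of small quantum cohomology near the large radius limit. Tau functions are understood up to the exponential of a quadratic form in the times, which reflects the constants in $\langle f,g\rangle$.

The targets in part 2 are those whose toric polygon is the trapezoid of height one with parallel sides $a$ and $b$. They include the local orbifold lines and their resolutions, so part 2 proves the conjecture of [BCRR]. The case $(a,b,m)=(1,1,0)$ is Brini's conjecture. The case $(a,0,1)$ is the $q$-deformed Gelfand–Dickey hierarchy of [R, §4.1], which therefore governs $[\mathbb C^2/\mathbb Z_a]\times\mathbb C$.

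## 3. Givental's formula in local coordinates

The construction of $R$ below is that of [E, DOSS]. To a Laurent series $f$ with odd part $\sum c_k\zeta^{2k+1}/(2k+1)!!$ attach $\hat f=\sum c_ky^k$. Then $\partial_x$ becomes $1/y$. On tuples, $\partial_j$ becomes $\partial_j-\pi_j/y$, where $\pi_j$ is the $j$-th coordinate projector.

Let $\mathbf e_j=\partial_j/p[j]$ be the orthonormal frame. The Levi-Civita connection is given by $\nabla_j\mathbf e_k=\beta_{jk}\mathbf e_j$ for $k\ne j$, and $\nabla_e\mathbf e_k=0$. Define $R(y)$ and $V^{ij}=\sum_{k,l\ge1}V^{ij}_{kl}\zeta_i^k\tilde\zeta_j^{\,l}$ by
$$R^{-1}\mathbf e_j=-y\,\hat\xi_j,\qquad B=d\tilde d\,\big(\delta_{ij}\log(\zeta_i-\tilde\zeta_j)+V^{ij}\big)\quad\text{near }(P_i,P_j).$$
Formula (1) and translation invariance give
$$\partial_jd\xi_k=\beta_{jk}\,d\xi_j\ \ (j\ne k),\qquad (e+\partial_x)\,d\xi_k=0,\qquad(\partial_x+\partial_{\tilde x})B=-\sum_jd\xi_j\otimes d\xi_j .$$
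In terms of $R$ and $V$ these say
$$(\partial_j-\pi_j/y)R^{-1}=R^{-1}(\nabla_j-\pi_j/y),\qquad (y+\tilde y)\hat V=1-R^{-1}(y)R^{-1}(\tilde y)^T. \tag{7}$$
So $R$ is a symplectic solution of Givental's equations, and it defines our CohFT [G1, T].

By (7), equation (2) is equivalent to
$$\nabla_j\bar f=\pi_j\big(\bar f-\bar f(0)\big)/y,\qquad \bar f=R\hat f. \tag{8}$$
Summing over $j$ gives $\bar f=\sum_k y^ke^k(\bar f(0))$. Hence a datum is determined by the vector $(f[i])$, and primary data correspond to flat vector fields.

Let $\tau(\sum s_k\zeta^k)$ be the Witten–Kontsevich tau function with dilaton-shifted times $(2k+1)!!\,s_{2k+1}$. Givental's formula for the ancestor potential at $\bar q=R\hat s$ is
$$\mathcal A(s)=e^{\Delta}\prod_i\tau(s_i)=\exp\sum_h\hbar^{2h-2}\mathcal F_h(s),\qquad \Delta=\frac{\hbar^2}2\sum V^{ij}_{kl}\frac{\partial^2}{\partial s_{ik}\partial s_{jl}} .$$
Restrict to the locus where all $s_{i1}=0$. There, for each $h$ and $n\ge1$, only finitely many $n$-th derivatives of $\mathcal F_h$ are nonzero. They are polynomials in $V$, $s$ and the $s_{i3}^{-1}$, and they vanish if $h=0$ and $n\le2$.

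Let $\mathcal J=\mathcal O(M)[u_i^{(k)},1/u_i']$. Since $\partial_X(c\,\zeta_i^k)=-kc\,u_i'\zeta_i^{k-2}+c'\zeta_i^k$, the operator $\partial_X$ is bijective on odd Laurent series over $\mathcal J$. From now on $s$ denotes the odd tuple with $\partial_Xs=p^{\rm odd}$. It begins with $s_i=-p[i]\zeta_i^3/(3u_i')+\cdots$.

**Lemma 1.** *For all data, $\partial_fs=f^{\rm odd}$, and*
$$\partial_{f_1}\cdots\partial_{f_n}F_h=d^n\mathcal F_h(s)[f_1,\dots,f_n]\qquad(n\ge1,\ 2h-2+n>0), \tag{9}$$
*where $\partial_f\partial_gF_0$ means $\langle f,g\rangle$. Moreover, the DZ hierarchy is a local deformation.*

*Proof.* By (2), $\partial_fp$ and $\partial_Xf$ have the same odd part. So $\partial_X(\partial_fs-f^{\rm odd})=0$, which gives the first claim.

Let $\mathsf S=1+O(1/y)$ be the calibration, so that $y\nabla_j\mathsf S=\pi_j\mathsf S$, and let $\phi_\alpha$ be a flat basis. The series $\bar f_{\alpha,k}=[\mathsf Sy^k\phi_\alpha]_+$ satisfy (8). They are the data of the descendant flows.

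The ancestor–descendant correspondence [G1] gives (9) for these data, with the right side evaluated at $\bar q=[\mathsf Sq]_+$. Here $q$ is the dilaton-shifted descendant variable, and $u$ is determined by $\bar q(0)=0$. Differentiating gives
$$\nabla_X\bar q=\sum_ju_j'\pi_j\bar q/y+e .$$
By (7), this means $R^{-1}\bar q=\hat s$.

By (2), both sides of (9) are fixed multilinear forms over $\mathcal J$ in finitely many odd Taylor coefficients of the data. At any point of $M$, linear combinations of the $f_{\alpha,k}$ realize arbitrary values of these coefficients. Hence (9) holds for all data.

For the same reason, $\langle\!\langle f,g\rangle\!\rangle$ has the form (3), with coefficients that might involve $1/U_i'$. The polynomiality theorem [BPS] states that each $\langle\!\langle f_{\alpha,k},f_{\beta,l}\rangle\!\rangle$ is a series of homogeneous differential polynomials in $U$. By the spanning property, the same holds for the coefficients of $c_k$. The normalization and the formula for the flows follow from the definition of $U$. ∎

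For any tuple $f$ of power series put $Y[f]=\mathcal A(s+\hbar f)/\mathcal A(s)=1+O(\hbar)$. Replacing $f$ by $-f$ has the same effect as replacing $\hbar$ by $-\hbar$. For a datum $f$, Lemma 1 gives
$$\log Y[f]=\sum_{n\ge1,\ 2h-2+n>0}\frac{\hbar^{2h-2+n}}{n!}\,\partial_f^nF_h,\qquad e^{\langle f,f\rangle}\,Y[f]\,Y[-f]=\mathcal E(f). \tag{10}$$

## 4. Wave functions are of Airy type

Fix $i$ and write $\zeta=\zeta_i$. Let $\mathbb K$ be $\mathcal J$ with a sixth root of $s_{i3}$ adjoined. Write $s_i=-\vartheta^3/3$. Then $\vartheta$ is odd in $\zeta$, and $v=\vartheta^2/2$ is a power series in $x-u_i$. Let
$$\Phi=e^{-\vartheta^3/3\hbar}\,\vartheta^{-1/2}\Big(1-\frac{5\hbar}{24\vartheta^3}+\cdots\Big)$$
be the formal solution of the Airy equation $\hbar^2\Phi_{vv}=2v\Phi$.

The space $\mathcal W=e^{s_i/\hbar}\zeta^{-1/2}\,\mathbb K((\zeta))[[\hbar]]$ is free over $\mathbb K((\zeta^2))[[\hbar]]$ with basis $\Phi,\hbar\Phi_v$. Let $\mathcal M$ be the span of this basis over $\mathbb K[[\zeta^2]][[\hbar]]$. It has three properties.

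**(a)** $\mathcal M$ is $\hbar$-adically closed, $\mathcal M\cap\hbar\mathcal W=\hbar\mathcal M$, and $\mathcal M/\hbar\mathcal M=e^{s_i/\hbar}\zeta^{-1/2}\mathbb K[[\zeta]]$.

**(b)** $\mathcal M$ is stable under $\hbar\partial$ for any derivation $\partial$ of $\mathbb K$, acting at fixed $x$.

**(c)** If $\psi,\chi\in\mathcal M$ and $\chi^*=\chi|_{\hbar\to-\hbar}$, then $\operatorname{Res}_{\zeta=0}\psi\chi^*dx=0$.

Property (a) is immediate from the basis, and (b) follows from the Airy equation. For (c), note that $\Phi\Phi^*$, $\Phi_v\Phi_v^*$ and $\Phi\Phi_v^*+\Phi_v\Phi^*$ are odd in $\zeta$, while the Wronskian is constant. So the even part of $\psi\chi^*$ is regular, and $dx=\zeta\,d\zeta$.

**Lemma 2.** *Let $P$ be near $P_i$, with coordinate $\zeta$. Let $g$ be a tuple of power series without constant terms, independent of $P$. Write $E$ in the coordinates $\zeta_j$. Then*
$$\psi_g:=e^{s_i(\zeta)/\hbar+g_i(\zeta)}\,\zeta^{-1/2}\,Y[\log E(\cdot,P)+g]\ \in\ \mathcal M .$$

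*Proof.* Let $\ell$ be the tuple with $i$-th entry $\log(1-\zeta_i/\zeta)$ and all other entries zero. Define the vertex operator
$$(\Gamma\Psi)(s)=e^{s_i(\zeta)/\hbar}\,\zeta^{-1/2}\,\Psi(s+\hbar\ell).$$

*Step 1. For every multi-index $I$, the series $\varphi_I=\partial^I(\Gamma\tau)/\tau$, evaluated at $s_i$, lies in $\mathcal M[\hbar^{-1}]$.*

At the point $s_i=-\zeta^3/3$ this is the Kontsevich and Kac–Schwarz description of $\tau$ in the Sato Grassmannian [Ko, KS]. That description says that all Taylor coefficients of $\Gamma\tau$ lie in $\mathbb C[\zeta^2,\hbar^{\pm1}]\Phi+\mathbb C[\zeta^2,\hbar^{\pm1}]\Phi_v$.

For general $s_i$, work over $\mathbb C[s_3^{\pm1/6},s_5,\dots]$, and let $\mathfrak m$ be the ideal of that point. Consider the polar parts of the two coordinates of $\varphi_I$. If they are nonzero, let $d$ be maximal such that all their coefficients lie in $\mathfrak m^d$.

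By (b), the derivatives in $s_3,s_5,\dots$ act on polar parts as a connection. Hence some $d$-fold derivative of $\varphi_I$ has nonzero polar part modulo $\mathfrak m$. But this derivative is a linear combination of the $\varphi_J$, and their polar parts vanish modulo $\mathfrak m$. This is a contradiction.

*Step 2.* Commuting $e^\Delta$ with $\Gamma$ gives
$$\Big(e^\Delta\,\Gamma\prod_j\tau\Big)(s)=e^{s_i(\zeta)/\hbar+V^{ii}(\zeta,\zeta)/2}\,\zeta^{-1/2}\,\mathcal A\big(s+\hbar\ell+\hbar V(\cdot,\zeta)\big).$$
Up to constant terms, $\log E(\cdot,P)=\ell+V(\cdot,\zeta)+c$, where the tuple $c$ does not depend on $P$. The ratio $E(\tilde\zeta,\zeta)/(\tilde\zeta-\zeta)$ is symmetric and equals $1$ on the diagonal, so $c_i(\zeta)=-V^{ii}(\zeta,\zeta)/2$. With $\tilde g=g+c$ we obtain
$$\psi_g=\mathcal A(s)^{-1}\Big(e^\Delta\,\Gamma\prod_j\tau\Big)(s+\hbar\tilde g).$$

Treat the coefficients of $V$ and $\tilde g$ as indeterminates. The coefficient of each monomial on the right is a finite $\mathbb K((\hbar))$-linear combination of the $\varphi_I$. By Step 1 it has no polar part. Each coefficient of $\psi_g$ in $\hbar$ and $\zeta$ is a polynomial in $V$ and $\tilde g$. So the polar parts of $\psi_g$ vanish identically. ∎

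## 5. Proof of Theorem A

### 5.1 Existence

For a divisor $D$ of degree zero on the universal cover, regarded as the boundary of a chain, put
$$G(D,n)=e^{\langle n,n\rangle/2+\langle n,D\rangle}\,Y[D+n].$$
Choose generic points $S_1,S_2,Q_1,Q_2$ and consider the following differential in $O$:
$$H(O)=\frac{E(O,Q_2)}{E(O,Q_1)E(O,S_1)E(O,S_2)}\sum_{n\in\mathcal N}G(O-Q_1,n)\,G(S_1+S_2-Q_2-O,-n).$$
At each order in $\hbar$ the summand is a polynomial in $n$ times a Gaussian, so the sum converges.

The differential $H$ is single-valued. Continuation along $\mathfrak a_l$ multiplies each term by $e^{4\pi in_l}=1$. Continuation along $\mathfrak b_l$ takes the term with index $n$ to the term with index $n+\mathfrak b_l$, by the automorphy of $E$.

Near $P_i$, each term is a constant multiple of $\psi_g\psi_{\tilde g}^*\,dx$. Here, with constant terms removed,
$$g=n-\log E(\cdot,Q_1),\qquad \tilde g=n+\log\frac{E(\cdot,Q_2)}{E(\cdot,S_1)E(\cdot,S_2)} .$$
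By Lemma 2 and (c), $H$ has no residue at $P_i$. Its residues at $Q_1,S_1,S_2$ therefore add up to zero. With $D_j=S_j-Q_j$, this says
$$\sum_n\Big(G(D_1,n)G(D_2,-n)-e^{\langle D_1,D_2\rangle}G(0,n)G(D_1+D_2,-n)\Big)$$
$$=\frac{E(S_1,Q_1)E(S_2,Q_2)}{E(S_1,Q_2)E(S_2,Q_1)}\sum_nG(S_2-Q_1,n)\,G(S_1-Q_2,-n).$$

Differentiate in $S_1$ at $S_1=Q_1=P$ and in $S_2$ at $S_2=Q_2=Q$. By (10), the right side becomes $-\sum_n\mathcal E(C-n)$. The left side becomes
$$-\sum_n\mathcal E(n)\Big(e^{-\hbar\partial_n}\langle\!\langle P,Q\rangle\!\rangle+\big(j_{-n}(P)-j_n(P)\big)\,j_{-n}(Q)\Big),$$
where $j_n(P)$ is the derivative of $\log G(S-P,n)$ at $S=P$. Again by (10), $j_n-j_{-n}=2J_n$. Symmetrizing under $n\mapsto-n$ gives (4).

### 5.2 Uniqueness

The second-order theta constants do not all vanish. So we can choose $\mathcal N$ with $\kappa=\sum_{n\in\mathcal N}e^{\langle n,n\rangle}\neq0$. From now on regard (4) as an identity of bidifferentials. At $\hbar=0$ it says
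$$T(P,Q):=\sum_ne^{\langle C+n,C+n\rangle}=\kappa B(P,Q)+\text{a holomorphic bidifferential}.$$

Suppose two local deformations satisfy (4) and first differ at order $\hbar^k$. Let $\delta$ be the difference of their forms $c_k$, evaluated at any jet.

The bidifferential $\delta(P,Q)$ determines $\delta$. In each variable it is a finite combination of the differentials with zero $\mathfrak a$-periods whose only singularity is $\zeta_i^{-2r}d\zeta_i$, with $r\ge1$. In particular, its polar parts contain only even powers of $\zeta_i$.

The flows enter (4) multiplied by $\hbar$, so their difference does not contribute at order $\hbar^k$. Subtract the two equations. Modulo terms that are regular at $P=P_i$ for generic $Q$, we get
$$T\,\delta(C,C)+\sum_lT_l\,\delta(C,\mathfrak b_l)\equiv\kappa\,\delta(P,Q)+\sum_l\delta(P,\mathfrak b_l)\,\omega_l(Q). \tag{11}$$
Here the $\omega_l$ are holomorphic differentials, and $T_l=2\sum_nn_le^{\langle C+n,C+n\rangle}$ has at most a double pole on the diagonal.

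Suppose $\delta$ has a pole at $P_i$. Write $\zeta=\zeta_i(P)$ and
$$\delta(P,Q)=\big(\zeta^{-d-1}\alpha(Q)+O(\zeta^{-d+1})\big)\,d\zeta,\qquad d\ge1\text{ odd},\quad\alpha\ne0 .$$
Let $\Xi$ be a symmetric termwise double primitive of $\delta$. Then
$$\delta(C,C)=\Xi(P,P)+\Xi(Q,Q)-2\Xi(P,Q),\qquad \Xi(P,Q)=-\frac{\zeta^{-d}}{d}\int^Q\!\alpha+\cdots .$$
By (11), $\Xi(P,P)$ has a pole of order at most $d+1$. Write $\Xi(P,P)=c\,\zeta^{-d-1}+\tilde c\,\zeta^{-d}+\cdots$.

The coefficient of $\zeta^{-d-1}d\zeta$ in (11) shows that $\alpha-c\,d\xi_i$ is holomorphic. Its $\mathfrak a$-periods vanish, so $\alpha=c\,d\xi_i$ and $c\ne0$.

The coefficient of $\zeta^{-d}d\zeta$ on the right of (11) is zero, because $d$ is odd. On the left it is
$$c\,\partial_\zeta T+\Big(\tilde c+\frac2d\int^Q\!\alpha\Big)T+\sum_l\text{const}\cdot T_l\qquad\text{at }\zeta=0 .$$
Let $\eta=\zeta_i(Q)$ tend to $0$. In these coordinates $T=\kappa(\eta-\zeta)^{-2}+O(1)$ and $\int^Q\alpha=-c/\eta+O(1)$. The coefficient of $\eta^{-3}$ is therefore $2c\kappa(1-1/d)$. Hence $d=1$.

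It follows that $\delta(P,Q)=\sum_i\epsilon_i\,d\xi_i(P)\,d\xi_i(Q)$ for some constants $\epsilon_i$. That is, $\delta(f,g)=\sum_i\epsilon_if[i]g[i]$. Now $\delta(p,f)=0$ for primary $f$, and the vectors $(f[i])$ of primary data span $\mathbb C^N$. So all $\epsilon_i=0$, and $\delta=0$. ∎

### 5.3 Proof of the Corollary

Define fast phases $\rho_l$ by $2\pi i\rho_l=\hbar\,\partial_{\mathfrak b_l}\log Z$. Treat them as independent variables subject to $2\pi i\,\hbar\,\partial_f\rho_l=\langle\!\langle f,\mathfrak b_l\rangle\!\rangle$. The series $\mathcal T$ is defined by
$$\mathcal T/Z=\sum_{n\in\mathbb Z^{\mathfrak g}}e^{2\pi i\,n\cdot\rho}\exp\sum_{j\ge2}\frac{\hbar^{j-2}}{j!}\,\partial_n^{j-2}\langle\!\langle n,n\rangle\!\rangle=\theta(\rho)+O(\hbar).$$
Each coefficient is a finite combination of derivatives of the Riemann theta function, with differential polynomials in $U$ as coefficients. In particular there are no small denominators.

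The Fourier component of (5) with index $k\in\mathbb Z^{\mathfrak g}$ is obtained from (4) with $\mathcal N=k/2+\mathbb Z^{\mathfrak g}$, by multiplying by $Z^2$ and applying $e^{\hbar\partial_{k/2}}$. So (5) is equivalent to (4).

Now let $x$ have degree two, with $x=w^{-2}$ at its only pole. Define times $t_k$ by $dx(P)\,\partial_P=\sum_kw^{k-1}dw\,\partial_{t_k}$, and take $X=t_1$. Their dispersionless pairings are the Taylor coefficients of $B-dw\,d\tilde w/(w-\tilde w)^2$. Put $\mathsf F=\hbar^2\log\mathcal T$ and $w(Q)=-w(P)$. The coefficient of $w^2$ in (5), divided by $\mathcal T^2$, gives
$$4\mathsf F_{13}-3\mathsf F_{22}=\hbar^2\mathsf F_{1111}+6\mathsf F_{11}^2 .$$
The differential attached to $t_2$ is $-dx$. Its flow, its periods and its regular part at the pole all vanish, so $\mathsf F_{22}=0$. Hence $q=\mathsf F_{11}$ solves
$$4q_{t_3}=\hbar^2q_{XXX}+12\,q\,q_X .$$
Its leading term is the $\mathfrak g$-gap theta-function solution, and its branch points $U_i$ evolve by the DZ flow $\partial_{t_3}$. ∎

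## 6. Proof of Theorem B

**The wave function.** Normalize $\xi_j(\infty)=0$. For $f=p$ or $f=f_\gamma$ we then have $\partial_jf=f[j]\xi_j$ exactly. Hence $\partial_fg=\partial_gf$ for any two such data, and we may adjoin a phase $\sigma$ with $\partial_f\sigma=f(P)$. Let $D$ be the datum of a path from $\infty$ to $P$, and set
$$\psi(P)=e^{\sigma/\hbar}\,(dz/dx)^{1/2}\,Y[D].$$
By (1), $\partial_j\log(dz/dx)=\xi_j(P)^2$. With $\langle f,D\rangle=f(P)$, formula (10) gives
$$r_f:=\hbar\,\partial_f\log\psi=\frac{e^{\hbar\partial_D}-1}{\hbar\partial_D}\,\langle\!\langle f,D\rangle\!\rangle . \tag{12}$$
The coefficients of $r_f-f(P)$ are rational in $z$. They have poles only at the $P_i$, and they vanish at $\infty$.

Symbols act on WKB series in the usual way, compatibly with $\star$. On $\psi$ the action is
$$\frac{\mathbf a\psi}{\psi}=\sum_{n\ge0}(\partial_p^n\mathbf a)\big|_{p=r_p}\cdot[t^n]\exp\sum_{k\ge2}\frac{t^k}{k!}(\hbar\partial_X)^{k-1}r_p . \tag{13}$$
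This equals $\mathbf a$ modulo $\hbar$. So near any point other than the $P_i$, the map $\mathbf a\mapsto\mathbf a\psi/\psi$ is a bijection on series with holomorphic coefficients.

This includes the poles of $dp$, because $\partial_p$, $r_p-p$ and $\partial_Xr_p$ are holomorphic there. Since $\partial_p$ vanishes at these points, $\mathbf a$ and $\mathbf a\psi/\psi$ have the same value there.

Define symbols $\mathbf x$ and $\tilde K_\gamma$ by
$$\mathbf x\psi=x\psi,\qquad \tilde K_\gamma\psi=\hbar\,\partial_\gamma\psi .$$
Then $\mu(\mathbf x)\psi=\mu(x)\psi$ for every germ $\mu$, and $\hbar\,\partial_\gamma\mathbf x=[\tilde K_\gamma,\mathbf x]$. A priori these symbols have poles at the $P_i$. The main point is that they do not.

**Regularity at $P_i$.** By Lemma 1, the derivatives $\partial_f(\sigma-s_i)$ are even power series in $\zeta_i$. So by (b), the module $\mathcal M'=e^{(\sigma-s_i)/\hbar}\mathcal M$ is stable under $\hbar\partial_X$ and $\hbar\partial_\gamma$. Lemma 2 with $g=-\log E(\cdot,\infty)$ shows that $\psi\in\mathcal M'$. Hence $x\psi$ and $\hbar\partial_\gamma\psi$ lie in $\mathcal M'$.

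We claim that $\mathbf a\psi\in\mathcal M'$ if and only if $\mathbf a$ is holomorphic at $P_i$.

Suppose $\mathbf a$ is holomorphic. If it is polynomial in $p$, then $\mathbf a\psi\in\mathcal M'$ by stability. In general, fix $k$ and subtract from $\mathbf a$ a Taylor polynomial of high degree. By (13), the remainder sends $\psi$ to a series whose first $k$ coefficients vanish to high order at $P_i$. Such a series lies in $\mathcal M'$ modulo $\hbar^k$. As $k$ is arbitrary, (a) gives $\mathbf a\psi\in\mathcal M'$.

Conversely, suppose $\mathbf a\psi\in\mathcal M'$ and that the coefficients $\mathbf a_0,\dots,\mathbf a_{k-1}$ are holomorphic. By the first part and (a),
$$(\mathbf a_k+\hbar\,\mathbf a_{k+1}+\cdots)\,\psi\in\mathcal M' .$$
The leading amplitude of $\psi$ is $\zeta_i^{-1/2}$ times a unit. So (a) shows that $\mathbf a_k$ is holomorphic. The claim follows by induction.

**Admissibility and part 2.** We have shown that $\mathbf x$ is holomorphic away from the poles of $dx$. The equation $W_o\psi=w_o\psi$ shows that $W_o$ is holomorphic at $o$. Since $\mathbf x=x(W_o)$, the $\mathbf x_k$ are meromorphic there, hence rational.

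The normalizations follow by comparing values at the poles of $dp$.

* In case (T), $W_0\psi/\psi$ vanishes at $0$, and $\Lambda W_\infty\psi/\psi$ equals $1$ at $\infty$.
* In case (K), $(z-W_\infty^{-1})\psi/\psi$ vanishes at $\infty$.

So $\mathbf x$ is admissible.

The symbol $\tilde K_\gamma$ is holomorphic off $\gamma$ and vanishes at $\infty$. By (12), $r_{f_\gamma}$ jumps by $\mu(x)$ across an edge, so $\tilde K_\gamma$ jumps by $\mu(\mathbf x)$. Liouville's theorem gives $\tilde K_\gamma=K_\gamma$. This proves (6).

**Part 1.** By (12) and Lemma 1, $r_p$ is a series of differential polynomials in $U$. Solving (13) recursively shows the same for $\mathbf x=\mathbf x[U]$. In particular, admissibility and (6) remain valid where some $U_i'$ vanish.

Suppose two admissible symbols with the same leading term first differ by $\hbar^k\delta$. Their symbols $W_o$ first differ by $\hbar^k\delta\,dw_o/dx$. So the vector field $\delta/dx$ has at most simple poles at the $P_i$ and no other poles. It has three prescribed zeros: one at $0$ and two at $\infty$ in case (T), or three at $\infty$ in case (K).

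Thus $\delta/dx$ is a section of a line bundle of degree $2+N-3=N-1$. It is therefore determined by its values at $N$ points $z_j$.

The derivatives $\partial x/\partial u_i$ at fixed $z$ satisfy the same conditions as $\delta$. They are independent, because their values at the $P_j$ are $\delta_{ij}$. Hence the $x(z_j;u)$ are local coordinates on $M$, and $U\mapsto(\mathbf x[U](z_j))_j$ is a Miura transformation. Given any admissible symbol, choose $U$ so that $\mathbf x[U]$ has the same values at the $z_j$. The two symbols then coincide.

**Part 3.** Let $\mathcal V$ be the space of vectors $(f_\gamma[i])$. By translation invariance, $e$ acts on $\mathcal V$ by differentiating the weights. Each descendant vector is killed by a power of $e$. So it suffices to show that $e$ is surjective on $\mathcal V$ and that $\mathcal V$ contains all primary vectors.

Given $\gamma$, replace its weights by primitives. The vertex conditions now fail by constants. Cancel each constant by an arc of constant weight leading to a small circle around a pole $o$, weighted by a multiple of $\log w_o$. The derivatives of the added weights vanish on the arcs and are holomorphic inside the circles, so they do not contribute to $f_\gamma[i]$. This proves surjectivity.

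For the same reason, the following cycles give primary vectors:

* arcs of weight $1$ between two poles, closed up by circles as above;
* circles around a pole $o$ with weight $w_o^{-k}$, where $k\ge1$ is less than the order of the pole of $dx$.

Suppose that $\sum_ic_if_\gamma[i]=0$ for all these cycles. Then $\xi=\sum c_i\xi_i$ vanishes at each pole of $dx$, to at least the order of that pole. So $\xi\,dx$ is a holomorphic differential on $\mathbb P^1$, which forces $c=0$. These cycles therefore span the $N$-dimensional space of primary vectors. ∎

## 7. Proof of Theorem C

**Part 1.** For generic $\mathbf A_0,\mathbf B_0$, the zeros, poles and critical points of $\lambda$ in $\mathbb C^*$ are simple, and $N=a+b$. Take $w_\infty=\lambda^{-1/(a+m)}$ and $w_0=\lambda^{1/(b+m)}$. At the other zeros and poles of $\lambda$ take $w_o=\lambda^{\pm1}$.

Put $L=e^{\mathbf x}$. By admissibility, $L=z^{a+m}(1+O(z^{-1}))$ at $\infty$ and $L=O(z^{b+m})$ at $0$. On $\mathbb C^*$ it is holomorphic except at the $b$ poles of $\lambda$, where $L^{-1}=W_o$ is holomorphic.

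We construct $\mathbf B=\mathbf B_0+O(\hbar)$ inductively so that $L\star\mathbf B$ is holomorphic on $\mathbb C^*$. Suppose this holds modulo $\hbar^k$, and let $\epsilon$ be the coefficient of $\hbar^k$ in $L\star\mathbf B$. The identity $\mathbf B=W_o\star(L\star\mathbf B)$ shows that $w_o\epsilon$ is holomorphic at each pole $o\in\mathbb C^*$ of $\lambda$. So $\epsilon$ has at most simple poles there.

Adding $\hbar^k\sum_{j=1}^bc_jz^{-j}$ to $\mathbf B$ changes $\epsilon$ by $\lambda\sum c_jz^{-j}$. By the Vandermonde determinant, exactly one choice of the $c_j$ removes the $b$ poles.

The behaviour at $0$ and $\infty$ now gives $L\star\mathbf B=\Lambda^m\mathbf A$, with $\mathbf A$ monic of degree $a$. The coefficients of $\mathbf A$ and $\mathbf B$ are differential polynomials in $U$, and their leading terms are coordinates on $M$. They therefore define a Miura transformation.

Put $L_1=W_\infty^{-1}$ and $L_2=W_0^{-1}$. A large counterclockwise circle with weight $w_\infty^{-r}$ gives $K_\gamma=(L_1^r)_+$ inside it. A small one around $0$ with weight $w_0^{-r}$ gives $K_\gamma=-(L_2^r)_-$ outside it. These are the 2D Toda flows $\partial_{t_r}$ and $\partial_{\bar t_r}$. All poles of $dx$ are simple, so the cycles constructed in Section 6 for the descendant flows have weights polynomial in $x$.

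Finally, the datum $D$ is $\log(z-z(P))$. Expanding it in $P$ gives
$$\partial_D=-\sum_r\frac{w_\infty^r}r\,\partial_{t_r}\quad\text{near }\infty,\qquad \partial_D=\partial_X+\sum_r\frac{w_0^r}r\,\partial_{\bar t_r}\quad\text{near }0 .$$
So (12) is the logarithmic derivative of Sato's formula $\psi=e^{\hbar\partial_D}Z/Z$ for the two Toda wave functions. The singular parts of $f(P)$ supply the usual exponential prefactors. Thus $Z$, extended along the commuting Toda flows, is a 2D Toda tau function.

**Parts 2 and 3.** We use the following result of Fang, Liu and Zong [FLZ, §§3, 4, 7]. Let $\mathcal X$ be a semi-projective toric Calabi–Yau 3-orbifold with generic Calabi–Yau weights $\nu_1,\nu_2$. On its mirror curve, with small complex moduli $q$, put $x=\nu_1\log z_1+\nu_2\log z$ and $p=\log z$. Under the mirror map, the Gromov–Witten theory of $\mathcal X$ is given by Givental's graph sum with the following ingredients, up to constant normalizations of $x$ and $p$:

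* the canonical coordinates are the critical values of $x$;
* the idempotents have lengths $p[i]$;
* the $R$-matrix is the Laplace transform of $B$.

The normalization of $x$ is absorbed in the weights, and that of $p$ rescales $\hbar$.

For smooth $\mathcal X$, the kernel $B$ is normalized on the vanishing cycles at large radius, which we take as $\mathfrak a$-cycles. Extend $dp$ over $M$ with constant residues and $\mathfrak a$-periods. It is primary by translation invariance. The Gromov–Witten CohFT is then the CohFT of Section 3, and part 3 follows from Theorem A.

In part 2 the mirror curve is rational, and the same identification holds for generic complex $m$. It remains to specialize $m$ to an integer $m_0\ne-a,-b$. Evaluate the ancestor correlators of both theories on the basis formed by the unit and the tangent vectors $q_l\,\partial/\partial q_l$.

On the Hurwitz side, each correlator is a symmetric rational expression in the critical points. It is therefore a rational function of $(q,m)$. It is regular at $(q,m_0)$ for generic $q$, since the critical points are then simple.

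On the Gromov–Witten side, each correlator is a power series in $q$ with coefficients rational in $m$. The weights of the noncompact one-dimensional orbits are proportional to the residues of $dx$, which are $\pm1$, $-(a+m)$ and $b+m$. None of them vanishes at $m_0$. So the corresponding subtorus has compact fixed locus, and the coefficients are regular at $m_0$ by localization.

We may therefore clear denominators and set $m=m_0$. The Gromov–Witten series converge for generic small $q$ and equal the Hurwitz correlators. Hence the two theories have the same DZ hierarchy. The total descendant potential of $\mathcal X$ is one of its tau functions, and part 1 completes the proof. ∎
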